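# Reachability and Semilinear Inductive Invariants for Extended Branching Vector Addition Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that reachability is decidable for extended branching vector addition systems. It follows that two-variable first-order logic on data trees is decidable. Our proof covers a larger model, which also contains plain branching systems and pushdown vector addition systems. For this model we show that unreachability is always witnessed by a semilinear inductive invariant, and that reachability lies in the hyper-Ackermannian class $\mathbf F_{\omega^\omega}$. To our knowledge, this is the first complexity upper bound for plain branching systems and for multiplicative exponential linear logic. It does not match the known Ackermann lower bound.

## 1 Introduction

**Context.** A branching vector addition system (BVAS) builds finite trees of counter vectors, in which each node sums its children and adds an action. Bizière, Leroux and Sutre [1] recently proved that reachability is decidable for this model. Their main theorem states that every semilinear superset of the reachability set contains a semilinear inductive invariant. They leave two questions open.

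The first is to obtain any complexity upper bound. The second is to decide reachability for *extended* BVAS with states (EBVASS), where a node may also pair any number of tokens of its left child with as many tokens of its right child. Jacquemard, Segoufin and Dimino [12] introduced EBVASS and proved their reachability problem equivalent to satisfiability of the logic $\mathrm{FO}^2(<,+1,\sim)$ on data trees, a problem going back to [4]. It is also equivalent to observational equivalence for a finitary fragment of ML [5].

**Challenges of the Extended Model.** The proof in [1] moves tokens from a child to its sibling, which pairing does not allow. It also uses geometric properties that come from reducing BVAS reachability sets to those of ordinary vector addition systems. The related fact that runs of bounded Strahler number suffice [2] is false for EBVASS (Example 3.3). Finally, pairing can give a counter a negative drift in the linear relaxation even though no actual loop decreases it.

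**Contributions.** We study *monotone branching systems*, a common generalization of BVAS, EBVASS and pushdown VASS. We answer both questions of [1] and extend its invariant theorem to this model (Theorem 3.1). The extension covers grammar VAS, for which the invariant property was discussed as a hypothesis in [3, Appendix E]. The proof has three main ingredients.

- An induction on a single integer, the *weight* of a system. Rules may carry non-semilinear relations, so a solved subsystem can be used inside a rule.
- A finitely generated relaxation of the reachability set, which is asymptotically exact in all positive interior directions.
- A saturation procedure for the remaining directions. It assumes that runs only use steps resembling those already known, and then uses the resulting algorithm to look for a violation of that assumption.

**Related work.** The closest work besides [1] is the decidability of pushdown VASS reachability by Guttenberg, Keskin and Meyer [11]. Their bound $\mathbf F_{\omega^{d+3}}$ in dimension $d$ is sharper than ours for that subclass. The balanced trees in Lemma 5.3 adapt their wide tree theorem, and they too decide pumpability by recursive calls on simpler systems.

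Our notion of approximation is essentially that of Guttenberg, Czerwiński and Lasota [10], who apply it to non-branching systems. The weight is inspired by the cycle-space rank of Leroux and Schmitz [16]. Lemma 4.2 adapts the Karp–Miller trees of [19], and Lemma 5.1 uses a shortening argument of the kind used for covering in [8]. Semilinear invariants for plain vector addition systems are due to Leroux [14].

## 2 Preliminaries

**Vectors.** Vectors are compared componentwise. A vector is *positive* if all its entries are positive, and *negative* if all are negative. We write $x|_J$ for the restriction of $x$ to a set $J$ of coordinates, $\mathbf 1$ for the all-ones vector, and ${\downarrow}S$ for the downward closure of $S$ in $\mathbb N^d$.

**Linear sets.** A *linear set* $b+A\mathbb N^k$ is given by its *base* $b$ and a matrix $A$ of *periods*. Its dimension is the rank of $A$. A *semilinear set* is a finite union of linear sets. Presburger-definable operations on semilinear sets are computable in elementary time. The nonnegative integer solutions of a linear system form finitely many linear sets with common periods, and these periods generate the homogeneous solutions. We use Farkas' lemma in the following form [18].

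**Fact 2.1.** Let $A,C$ be integer matrices. If $Au=Ct$ has no solution with $u$ positive and $t\ge0$, there is an integer vector $\mu$ with $\mu A\ge0$, $\mu A\ne0$ and $\mu C\le0$.

**Approximations.** The linear set $b+A\mathbb N^k$ *fits* a set $S$ if, for all $u\in\mathbb Z^k$ and all positive $w\in\mathbb N^k$,
$$b+A(u+nw)\in S\quad\text{for all large }n.$$
An *approximation* of $S$ is a finite family of linear sets that each fit $S$ and together cover $S$. It is empty exactly when $S$ is empty.

**Definition 2.2.** A set $S$ of vectors of natural numbers is *approximable* if two algorithms are given. The first computes an approximation of $S\cap\Phi$ from a semilinear *query* $\Phi$. The second computes, for a returned linear set and for $u,w$ as above, a threshold beyond which $n$ is large enough.

A *pair* $S\subseteq S'$ is approximable if the same holds with linear sets that cover $S\cap\Phi$ and fit $S'\cap\Phi$.

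Semilinear sets are approximable. Whenever we write "for all large $n$", a threshold can be computed by following the proof. The next lemma, largely in the spirit of [10], is proved in Appendix A.

**Lemma 2.3.** Approximable sets, and pairs, are effectively closed under finite union, product, projection and intersection with semilinear sets. Moreover:

(a) The bases of the returned linear sets can be required to lie in $S\cap\Phi$ (for pairs, in $S'\cap\Phi$).

(b) If a product of approximable sets is disjoint from a semilinear set $\Psi$, then the factors have semilinear supersets whose product is disjoint from $\Psi$.

## 3 Monotone Branching Systems and Overview of the Approach

A *monotone branching system* $\Sigma$, or simply *system*, has $d$ counters, a finite set $Q$ of states and finitely many rules. A rule $r$ has a *head* $q\in Q$, child states $q_1,\dots,q_n$ with $n\in\{0,1,2\}$, and an approximable relation $R_r\subseteq(\mathbb N^d)^{1+n}$.

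An element $t=(y;x_1,\dots,x_n)$ of $R_r$ is an *instance*. We write $y(t)$ and $x_i(t)$ for its components and $\delta(t)=y-\sum_i x_i$ for its *effect*. The instance applies to values $s_i\ge x_i$, with result
$$y+\sum_i(s_i-x_i).$$

A *run* is a finite tree whose nodes carry a state and a value, each obtained by applying a rule to the children. The set of root values of runs with root state $q$ is $\mathrm{Reach}(q)$. An *invariant* is a family $(I(q))_{q\in Q}$ of semilinear sets closed under all rules, including the nullary ones.

**Theorem 3.1.** The following hold for every system.

- **(A)** Each set $\mathrm{Reach}(q)$ is approximable.
- **(I)** For all semilinear sets $\Phi(q)\supseteq\mathrm{Reach}(q)$, there is an invariant $I$ with $I(q)\subseteq\Phi(q)$ for all $q$.
- **(C)** For systems with semilinear rule relations, deciding whether $\mathrm{Reach}(q)$ meets a given semilinear set is in $\mathbf F_{\omega^\omega}$. For fixed $d$ it is in $\mathbf F_{\omega^{O(d)}}$.

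The three models of the introduction are systems with semilinear relations.

- *BVAS.* The binary instance $(0;0,0)$ sums two values. An action $a=a^+-a^-$ is the unary instance $(a^+;a^-)$, and initial configurations are nullary instances. Auxiliary states handle larger arities. For these systems, (I) is the main theorem of [1].
- *EBVASS.* Let $1_i$ be the $i$th unit vector. A merging transition of [12] is a binary rule. Its relation is generated under addition by $(1_k;1_i,1_j)$ and $(1_k;1_j,1_i)$, for all constraints $C_i\ominus C_j\to C_k$. The other transitions are as for BVAS, and node labels are stored in states.
- *Grammar VAS, equivalently pushdown VASS.* Double the counters, so that a value is a pair (source, target). A terminal $a$ is a nullary rule with instances $(x,x+a)$. A production $X\to YZ$ is a binary rule with instances $((x,z);(x,y),(y,z))$. By monotonicity, $\mathrm{Reach}(X)$ is the reachability relation of $X$.

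The reductions of [5, 7, 12, 13] give the following.

**Corollary 3.2.** Reachability for BVAS and EBVASS, and provability in multiplicative exponential linear logic, are in $\mathbf F_{\omega^\omega}$. Satisfiability of $\mathrm{FO}^2(<,+1,\sim)$ on data trees is decidable, and so is observational equivalence for the ML fragment of [5].

**Example 3.3.** Take one state and two counters $(h,n)$. Leaves have value $(0,1)$. A binary node adds $1$ to $h$, and may replace pairs of $h$-tokens, one from each child, by single $h$-tokens. The reachability set is $\{(h,n):\log_2n\le h<n\}$. The value $(h,2^h)$ requires the complete binary tree of height $h$.

**Steps.** Let $r$ be a rule with head $q$ and let $i$ be a child position. A *step* from $q_i$ to $q$ consists of $r$, $i$, an instance $t$ and, if $r$ is binary, a *side value* $s\ge x_j(t)$. The letter $j$ denotes the other child position. The *leftover* is $\ell=s-x_j(t)$, or $\ell=0$ if $r$ is unary. The step applies to every value at least $x_i(t)$, and adds its *effect* $y(t)-x_i(t)+\ell$.

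A step is *real* if it is unary or $s\in\mathrm{Reach}(q_j)$. Real steps preserve reachability, and each edge of a run gives a real step. Steps form *paths* and *loops* in the graph of states, and $\Delta(\pi)$ denotes the total effect of a path $\pi$. A path applies to all sufficiently large values. It decomposes into a simple path and simple loops.

**Weight.** A *circulation* assigns rational coefficients, of either sign, to finitely many rule instances, so that each state has the same total coefficient as a head and as a child. The effects of circulations form a vector space $V(\Sigma)\subseteq\mathbb Q^d$. It contains the effect of every real loop, and $\delta(t)-\delta(t')$ for any two instances of one rule. The *weight* of $\Sigma$ is
$$d+\dim V(\Sigma)+\begin{cases}1&\text{if $\Sigma$ has a binary rule,}\\0&\text{otherwise.}\end{cases}$$
It is at most $2d+1$.

**Restrictions.** Fix $Q'\subseteq Q$, a set $T$ of counters, a bound $B$, and approximable sets $W(q)\subseteq\mathrm{Reach}(q)$. The corresponding *restriction* is the least family $X$ with the following property: if a rule with head $q\in Q'$ is applied to children in $X\cup W$, and the result is below $B$ on $T$, then the result is in $X(q)$.

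**Lemma 3.4.** After the counters of $T$ are moved into the states, $X$ is the family of reachability sets of a system $\Sigma'$ whose weight is at most that of $\Sigma$ minus $|T|$.

*Proof.* The states of $\Sigma'$ are the pairs $(q,v)$ with $q\in Q'$ and $v\in\{0,\dots,B-1\}^T$. A rule of $\Sigma'$ chooses a rule $r$ of $\Sigma$ and a set of *inner* children. It also chooses the values on $T$ of the head and of the inner children.

Its instances come from $t\in R_r$ and from values $s_j\in W(q_j)$, with $s_j\ge x_j(t)$, for the other children, subject to consistency on $T$. Outside $T$, such an instance consumes $x_i(t)$ from inner child $i$ and produces $y(t)+\sum_j(s_j-x_j(t))$. These relations are approximable by Lemma 2.3.

Replacing each instance by $t$ together with runs for the $s_j$ lifts circulations of $\Sigma'$ to circulations of $\Sigma$. So $V(\Sigma')$ is contained in a projection of $V(\Sigma)$. ∎

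Given $B$, we define the *thin sets* $Y_T$, for nonempty $T$, by induction on $T$. The family $Y_T$ is the restriction with $Q'=Q$ and $W=\bigcup_{\emptyset\ne T'\subsetneq T}Y_{T'}$. In particular, $Y_{\{i\}}$ collects the values of runs in which counter $i$ stays below $B$.

**Overview.** If $d=0$, a system is a tree automaton and (A) and (I) are immediate. In Sections 4–7 we consider systems with $d\ge1$ and weight at most $k$, and **assume (A) and (I) for all systems of weight less than $k$**. By Lemma 3.4, thin sets are then approximable.

Section 4 reduces (A) to *regular* systems. Section 5 describes their geometry, and Section 6 proves (A) for them. Section 7 derives (I) from the same constructions, and Section 8 proves (C).

## 4 Reduction to Regular Systems

A system is *normal* if each rule $r$ comes with a linear set $b_r+A_r\mathbb N^{k_r}$ that covers and fits $R_r$, with $b_r\in R_r$. By Lemma 2.3(a), we can make a system normal by splitting its rules and discarding the empty ones. This does not change the reachability sets or increase the weight. We call $u$ a *parameter* of the instance $b_r+A_ru$, and regard steps and runs as carrying such parameters.

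A state $q$ is *large* if ${\downarrow}\mathrm{Reach}(q)=\mathbb N^d$. A system is *regular* if it is normal, all its states are large, the graph with edges from child states to heads is strongly connected, and one of the following holds.

- **(L)** There is no binary rule and exactly one nullary rule.
- **(B)** There is a binary rule. For each nullary rule $r_0$, some binary rule $r$ has a child state $q_j$ equal to the head of $r_0$, with $b_{r_0}\ge x_j(b_r)$.

**Proposition 4.1.** If (A) holds for regular systems of weight at most $k$, it holds for all systems of weight at most $k$.

We first deal with the states that are not large. The following lemma is proved in Appendix B.

**Lemma 4.2.** For each $q$ one can compute finitely many vectors in $(\mathbb N\cup\{\omega\})^d$ whose downward closure in $\mathbb N^d$ is ${\downarrow}\mathrm{Reach}(q)$.

Let $B$ exceed all finite entries of these vectors. For a set $T$ of counters, let $D_T(q)$ be the set of $s\in\mathbb N^d$ that are below $B$ on $T$ and satisfy $s+v\in{\downarrow}\mathrm{Reach}(q)$ for all $v\in\mathbb N^d$ vanishing on $T$. This set is semilinear. The set $D_\emptyset(q)$ is $\mathbb N^d$ if $q$ is large, and is empty otherwise.

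**Lemma 4.3.** Suppose a rule with head $q$, applied to values $s_i\in D_{T_i}(q_i)$, gives $s$. Then $s\in D_T(q)$, where $T$ is the set of counters that belong to every $T_i$ and on which $s$ is below $B$.

*Proof.* A vector $v\geq 0$ that vanishes on $\bigcap_iT_i$ is a sum of vectors $v_i\geq 0$ vanishing on $T_i$. Applying the same instance to reachable values above the $s_i+v_i$ shows $s+v\in{\downarrow}\mathrm{Reach}(q)$. So one of the vectors of Lemma 4.2 dominates $s$ and is $\omega$ outside $\bigcap_iT_i$. That vector is also $\omega$ wherever $s$ is at least $B$. ∎

*Proof of Proposition 4.1.* There are three stages.

*Stage 1.* By Lemma 4.3, the value of a run lies in $D_T(q)$, where $T$ is the set of counters that stay below $B$ throughout the run. If $q$ is not large, then $T\ne\emptyset$. Hence $\mathrm{Reach}(q)=\bigcup_iY_{\{i\}}(q)$, which is approximable. Restrict the system to its large states, with $T=\emptyset$ and with $W=\mathrm{Reach}$ on the other states. Normalize the result.

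*Stage 2.* Process the strongly connected components in topological order. Restrict to each component, with $T=\emptyset$ and with $W=\mathrm{Reach}$ on the earlier components. All states are large, so no edge inside the component is lost. After normalizing, we have a strongly connected system whose states are all large.

*Stage 3.* Suppose there is no binary rule. Consider separately, for each nullary rule, the system with only that nullary rule. By strong connectivity, either all its states are large and it is regular, or none is and Stage 1 applies. Take the union of the results.

Suppose there is a binary rule. Deleting the binary rules lowers the weight, so the resulting reachability sets $N(q)$ are approximable. Form $\Sigma'$ by replacing the nullary rules of $\Sigma$ with new ones. For each binary rule $r$ and position $j$, there is a nullary rule with head $q_j$ and relation
$$\{s\in N(q_j):s\ge x_j(b_r)\}.$$
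Normalize these rules. Every run of $\Sigma$ with a binary node yields a run of $\Sigma'$ with the same value, so $\mathrm{Reach}_\Sigma=\mathrm{Reach}_{\Sigma'}\cup N$.

Large values can be carried around a loop through a binary rule, so all states of $\Sigma'$ are large. Circulations lift as in Lemma 3.4. Thus $\Sigma'$ is regular and has weight at most $k$. ∎

## 5 Geometry of Regular Systems

Let $\Sigma$ be regular. We construct a finitely generated relaxation of its reachability sets and show that it is asymptotically exact in positive interior directions.

### 5.1 Generators

We will choose a finite set of real steps with base instances $b_r$, called *small* steps. Let $G$ be the matrix with a column $\Delta(\theta)$ for each simple loop $\theta$ of small steps, and a column $\delta(a)$ for each period $a$ of each rule. Let $P$ be the monoid and $\Lambda$ the group generated by these columns.

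All columns of $G$ lie in $V(\Sigma)$. For periods this holds because the linear set of a rule fits its relation, so that $a$ is a difference of two instances.

A step is *tame* if its effect lies in $\Delta(\pi)+P$ for a small step $\pi$ with the same rule and position. The effect of a path of tame steps is the effect of a simple path of small steps with the same ends, plus an element of $P$. In particular, loops of tame steps have their effect in $P$.

**Lemma 5.1.** One can compute a set of small steps, with at least one for each rule and child position, such that every real step is tame.

*Proof.* For a rule $r$ and $c\in\mathbb N^d$, let $M(r,c)$ be the set of tuples $(u,c_1,\dots,c_n)$ such that $b_r+A_ru$ belongs to $R_r$ and applies to $c_1,\dots,c_n$ with a result at least $c$. This set is approximable. Lemma 2.3(a) gives a finite subset $M_0(r,c)$ such that each element of $M(r,c)$ dominates an element of $M_0(r,c)$.

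A *plan* for $(q,c)$ is a finite tree labelled by pairs (state, demand), with root $(q,c)$. A node $(p,a)$ chooses a rule $r$ with head $p$ and a tuple $(u,c_1,\dots,c_n)\in M_0(r,a)$, and has children $(q_i,c_i)$. We forbid a node $(p,a)$ to have a proper descendant $(p,a')$ with $a'\ge a$.

By the lemmas of Dickson and König, there are finitely many plans for $(q,c)$, and we can list them. Applying the chosen instances turns a plan into a run with value at least $c$.

The small steps are the unary steps with base instance, and the binary steps with base instance whose side value is the value of a plan for $(q_j,x_j(b_r))$.

We claim that if a run $\sigma$ has state $q$ and value $s\ge c$, then $s\in s'+P$ for the value $s'$ of some plan for $(q,c)$. We use induction on the size of $\sigma$.

Descend to a lowest node of $\sigma$ with state $q$ and value at least $c$. Choose a tuple of $M_0(r,c)$ below the tuple formed by the parameter of that node and the values of its children. Continue in the same way in each child, with its new demand. Because we always choose lowest nodes, the result is a plan.

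This plan arises from $\sigma$ by lowering parameters and deleting loops. The side values of the deleted loops are values of proper subruns. The induction hypothesis, with the demands $x_j(b_r)$, shows that their steps are tame. So the effects of the deleted loops lie in $P$, which proves the claim.

By the claim, all real steps are tame. Since all states are large, every demand has a plan, so the required small steps exist. ∎

Listing plans also lets us compute a reachable value above any given vector.

Let $Z(q)$ be the union of the sets $b_r+\Delta(\pi)+P$, where $r$ is nullary and $\pi$ is a simple path of small steps from the head of $r$ to $q$. The family $Z$ contains all nullary instances and is closed under tame steps. Hence $\mathrm{Reach}(q)\subseteq Z(q)$.

**Lemma 5.2.** Each $Z(q)$ lies in a single coset $H(q)$ of $\Lambda$. The effect of a tame step from $p$ to $q$ translates $H(p)$ onto $H(q)$.

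*Proof.* By strong connectivity, tame paths with the same ends have congruent effects modulo $\Lambda$. Fix a state $q_0$. Define the *class* of a value $s$ at $p$ as $s+\Delta(\pi)+\Lambda$, where $\pi$ is any tame path from $p$ to $q_0$. Tame steps preserve classes. It suffices to show that the bases of all nullary rules have the same class.

In case (L) there is only one such base. In case (B), carry one sufficiently large reachable value along paths of small steps. This gives, at every state, a reachable value above all the $x_i(b_r)$, and these values have a common class. By (B), each nullary base can be combined with one of them by a binary rule. The result comes from either child by a real step, so the two children have the same class. ∎

### 5.2 Positive Directions

A vector is *interior* if it equals $Gw$ for a positive integer vector $w$.

**Lemma 5.3.** If $e$ is interior and positive, and $x\in H(q)$, then $x+ne\in\mathrm{Reach}(q)$ for all large $n$.

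*Proof.* It suffices to treat the large multiples $n$ of an integer $M$ that does not depend on $x$, since we can then replace $x$ by $x+ie$ for $i<M$.

In case (L), let $q_0$ be the head of the nullary rule, and call the columns of $G$ coming from that rule *initial*. In case (B), let $q_0$ be any state, and call no column initial. Write $e=Gw_0+Gw_1$, splitting a positive coefficient vector into its initial and non-initial parts.

*The seed.* We find $x_0$, a real loop $\theta$ at $q_0$ and a rational $\varepsilon>0$ with the following properties.

1. We have $\Delta(\theta)=Gv$, where $v$ is supported on the non-initial columns.
2. The vector $e_0=Gw_0+\varepsilon Gv$ is positive, and $w'=w_1-\varepsilon v$ is positive on the non-initial columns.
3. For every integer vector $z_0$ supported on the initial columns, $x_0+Gz_0+ne_0\in\mathrm{Reach}(q_0)$ for all large $n$ with $\varepsilon n$ an integer.

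In case (B), choose a loop through a binary rule, with a side value so large that its effect is positive. Choose a reachable $x_0$ to which it applies, take $\varepsilon$ small, and iterate the loop $\varepsilon n$ times.

In case (L), let $x_0$ be the base of the nullary rule, and let $T$ be the union of the supports of its periods. Since $q_0$ is large, some run has state $q_0$ and a value exceeding $x_0$ in every entry. This run is a leaf followed by a loop $\theta$ of unary steps. The effect of $\theta$ is positive outside $T$. The loop applies to every value that is at least $x_0$ outside $T$ and large enough on $T$.

For large $n$, the vector $x_0+Gz_0+nGw_0$ is a nullary instance. It grows linearly with $n$ on $T$. For small $\varepsilon$, we can therefore apply $\theta$ to it $\varepsilon n$ times, and property 2 holds.

*The gadget.* We build a fixed tree shape with root state $q_0$ and $m\ge1$ holes of state $q_0$. Starting from a hole, we chain the following pieces, connecting them by paths of small steps.

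- For each simple loop of small steps, a piece iterates that loop.
- For each unary or binary rule $r$, a piece applies an instance $b_r+A_ru$. If $r$ is binary, its other child is fed from a new hole through a path of small steps.
- In case (B), for each nullary rule $r$, a piece performs a binary step with base instance and side value $b_r+A_ru$. Condition (B) provides such a step.

In case (L) we have $m=1$. The iteration counts and parameters form a coefficient vector $z\geq 0$ on the non-initial columns. The total consumption in the gadget is $O(1+\|z\|)$.

Hence there are constants $\kappa$ and $\gamma\in\mathbb Z^d$ with the following property. Suppose the selected instances belong to their relations, and the holes are filled with reachable values whose entries are at least $\kappa(1+\|z\|)$. Then the sum of these values plus $\gamma+Gz$ lies in $\mathrm{Reach}(q_0)$.

*The tree.* Let $\eta>0$ be the least entry of $e_0$ and $e$. Choose an integer $h\ge1$ with $\kappa m\|w'\|/h<\eta$, and put
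$$e_i=e_0+\tfrac ihGw'\qquad(0\le i\le h).$$
Then $e_h=e$, and all entries of all $e_i$ are at least $\eta$. Let $M$ be $hm^h$ times the denominator of $\varepsilon$. For large multiples $n$ of $M$, we construct runs with values
$$x_i+\frac n{m^{h-i}}\,e_i,\qquad\text{where }x_i=mx_{i-1}+\gamma\ \text{ for } i\geq 1.$$

Level $0$ is the seed. For level $i$, fill the gadget with $m$ copies of level $i-1$ and take $z=nw'/(hm^{h-i})$. The selected instances belong to their relations for large $n$, because $w'$ is positive. The holes are large enough by the choice of $h$.

Finally, follow a fixed path from $q_0$ to $q$. We obtain $x'+ne\in\mathrm{Reach}(q)$, with $x'$ independent of $n$. By Lemma 5.2, $x-x'=Gz'$ for an integer vector $z'$. Add the non-initial part of $z'$ to the coefficients of the top gadget. In case (L), add its initial part to the unique seed. For large $n$, these constant changes keep the run valid, and its value is $x+ne$. ∎

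## 6 Approximating Regular Systems by Saturation

**Proposition 6.1.** Property (A) holds for regular systems of weight at most $k$.

We keep the notation of Section 5. What remains is to handle directions that vanish on some counters.

### 6.1 Good Pairs

Let $J$ be a set of counters. A *$J$-direction* is an interior vector that is zero on $J$ and positive elsewhere. Call $J$ *active* if it has one.

A pair $(q,a)$ with $a\in\mathbb N^J$ is *good* if the following holds: for every $J$-direction $e$ and every $x\in H(q)$ with $x|_J\ge a$, we have $x+ne\in\mathrm{Reach}(q)$ for all large $n$.

**Lemma 6.2.**

(i) If a real loop $\theta$ at $q$ has negative effect on $J$ and applies to $c$, then $(q,(c+\Delta(\theta))|_J)$ is good.

(ii) If $(p,a)$ is good and a real step $\pi$ from $p$ to $q$ satisfies $x_i(t)|_J\le a$, then $(q,a+\Delta(\pi)|_J)$ is good.

*Proof.* (i) For a large integer $M$, the vector $Me-\Delta(\theta)$ is interior and positive. By Lemma 5.3, $x+n(Me-\Delta(\theta))$ is reachable for large $n$. Apply $\theta$ to it $n$ times. Before each application, the value is at least $c$ on $J$, and at least linear in $n$ elsewhere. So $x+nMe$ is reachable. Replacing $x$ by $x+ie$ for $i<M$ handles the other residues.

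(ii) For large $n$, the value $x-\Delta(\pi)+ne$ is reachable at $p$, and $\pi$ applies to it. ∎

### 6.2 Known Steps

The algorithm maintains a finite set of real steps, called *known*, which includes the small steps.

For a rule $r$ and position $i$, a *drift* is a vector
$$y(A_ru)-x_i(A_ru)+\ell,$$
where $u,\ell\ge0$ are rational. If $r$ is unary, we require $\ell=0$. If $r$ is binary, we require $x_j(A_ru)+\ell$ to lie in the span of $G$.

Let $\mathcal K$ be the cone generated by all drifts and by the effects of simple loops of known steps. It is finitely generated and computable. An active set $J$ is *descending* if $\mathcal K$ contains a vector that is negative on $J$.

**Lemma 6.3.** If $J$ is descending, one can compute at each state a real loop with negative effect on $J$.

*Proof.* Fix a state $q$. Take the restrictions to $J$ of the nonnegative multiples of effects of real loops at $q$. Their closure $\mathcal L$ is a convex cone. Since negativity is an open condition, it suffices to show that $\mathcal L$ contains the restrictions of the generators of $\mathcal K$.

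For a loop of known steps, iterate it many times and connect it to $q$ by fixed paths.

Consider a drift of a binary rule. After scaling, $u$ and $\ell$ are integral and $s=x_j(A_ru)+\ell$ lies in $\Lambda$. Since $q_j$ is large, some $g\in\Lambda$ exceeds $x_j(A_r\mathbf 1)$ in every entry. Let $e$ be a $J$-direction. Given an integer $N\geq 1$, choose $M$ so that the positive vector $e'=Ns+g+Me$ is interior.

Fix $x\in H(q_j)$. For large $n$, Lemma 5.3 makes $x+ne'$ reachable at $q_j$, and $b_r+nA_r(Nu+\mathbf 1)$ is an instance. Together they form a real step, because the leftover is a constant plus $n$ times the positive vector
$$N\ell+g-x_j(A_r\mathbf 1)+Me.$$
On $J$, the effect of this step is $nN$ times the drift, plus $n$ times a vector independent of $N$, plus a constant. Close the step into a loop at $q$ with fixed paths and divide by $nN$. Letting $n$ and then $N$ grow gives the drift.

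For a unary rule, use the same instance with no side value. Choosing $N$ and $n$ large enough makes the construction effective. ∎

For each descending $J$, the algorithm also maintains nonempty upward-closed sets $U_J(q)\subseteq\mathbb N^J$ such that $(q,a)$ is good for all $a\in U_J(q)$. Lemmas 6.3 and 6.2(i) provide initial values.

A step $\pi$ from $p$ to $q$, real or not, is *compliant* if it satisfies three conditions.

- **(C1)** It is tame, and its side value, if any, lies in $H(q_j)$.
- **(C2)** Its parameter and leftover dominate those of a known step with the same rule and position.
- **(C3)** For each descending $J$ and each $a\in U_J(p)$ with $a\ge x_i(t)|_J$, we have $a+\Delta(\pi)|_J\in U_J(q)$.

These are Presburger conditions on the parameter and the side value. Real steps always satisfy (C1). By (C1) and (C2), the effect of a compliant step is the effect of a known step with the same ends, plus a drift.

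A run is *compliant* if all its steps are. Let $\mathrm{Comp}(q)\subseteq\mathrm{Reach}(q)$ be the set of values of compliant runs.

### 6.3 Queries on Compliant Runs

The next lemma is the reason for these conditions.

**Lemma 6.4.** Let $J$ be active, $q\in Q$ and $a\in\mathbb N^J$. Assume that $J$ is not descending, or that $a\notin U_J(q)$. One can compute a bound $B$ and semilinear sets $L_T(p)$, for nonempty $T\subseteq J$, whose elements are below $B$ on $T$, such that:

1. Every $s\in\mathbb N^d$ with $s|_J=a$ lies in some $L_T(q)$.
2. If a compliant step from $p$ to $p'$ takes $s$ to $s'\in L_T(p')$, then $s\in L_{T'}(p)$ for some nonempty $T'\subseteq T$.

Consequently, every $s\in\mathrm{Comp}(q)$ with $s|_J=a$ lies in a thin set $Y_T(q)$ with bound $B$.

*Proof.* Suppose $J$ is not descending. Fact 2.1 gives a nonzero $\nu\ge0$, supported in $J$, that is nonnegative on $\mathcal K$. Let $\lambda(p)$ be the minimum of $\nu\cdot\Delta(\pi)$ over paths $\pi$ of known steps from $p$ to $q$. It is finite, and $\lambda(q)=0$. The quantity $\nu\cdot s+\lambda(p)$ never decreases along compliant steps.

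Choose a counter $i$ in the support of $\nu$, and put
$$L_{\{i\}}(p)=\{s\in\mathbb N^d:\nu\cdot s+\lambda(p)\le\nu|_J\cdot a\}.$$
Let the other $L_T$ be empty. Counter $i$ is bounded on these sets, which gives $B$.

Suppose $J$ is descending. Since $a\notin U_J(q)$ and $U_J(q)\neq\emptyset$, the set $J$ is nonempty. Let $B$ exceed the entries of $a$ and of the minimal elements of all $U_J(p)$. Let $L_T(p)$ consist of the $s$ that are below $B$ on $T$ and agree on $T$ with no element of $U_J(p)$. Property 1 holds with $T=J$.

For property 2, let $T'=\{i\in T:s(i)<B\}$. Suppose $s$ agrees on $T'$ with an element of $U_J(p)$. By the choice of $B$, the vector equal to $s$ on $T$ and to $\max(s,B)$ on $J\setminus T$ then lies in $U_J(p)$. By (C3), adding the effect of the step gives an element of $U_J(p')$ that agrees with $s'$ on $T$. This contradicts $s'\in L_T(p')$.

So $s$ agrees on $T'$ with no element of $U_J(p)$. As $U_J(p)$ is nonempty, so is $T'$, and $s\in L_{T'}(p)$.

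Finally, property 2 and induction on runs give $\mathrm{Comp}(p)\cap L_T(p)\subseteq Y_T(p)$. ∎

**Lemma 6.5.** The pair $\mathrm{Comp}(q)\subseteq\mathrm{Reach}(q)$ is approximable.

*Proof.* It suffices to treat a linear query $\Phi=c+C\mathbb N^l$.

*Case 1: the equation $Gw=Ct$ has no solution with $w$ positive and $t\geq 0$.* Fact 2.1 gives $\mu$ with $\mu G\ge0$, $\mu G\ne0$ and $\mu C\le0$. Let $\lambda(p)$ be the minimum of $\mu\cdot\Delta(\pi)$ over paths $\pi$ of small steps from $p$ to $q$. Then $\lambda(q)=0$, and $\mu\cdot s+\lambda(p)$ never decreases along tame steps.

Every node of a run with root state $q$ and value in $\Phi$ therefore has a state $p$ and a value $s$ satisfying
$$s\in Z(p),\qquad\mu\cdot s+\lambda(p)\le\mu\cdot c.\tag{1}$$
Since $\mu$ is bounded below on $Z(p)$, condition (1) implies $|\mu\cdot s|\le B$ for a computable $B$.

Let $\Sigma_\mu$ have the states $(p,m)$ with $|m|\le B$. Its rules are those of $\Sigma$, with head value $m$ and child values $m_i$, restricted to the instances satisfying $m=\mu\cdot\delta(t)+\sum_im_i$. The union of the reachability sets of the states $(q,m)$ agrees with $\mathrm{Reach}(q)$ on $\Phi$.

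We have $V(\Sigma_\mu)\subseteq V(\Sigma)\cap\mu^\perp$. Some column of $G$ lies in $V(\Sigma)\setminus\mu^\perp$. So $\Sigma_\mu$ has smaller weight, and the induction hypothesis answers the query.

*Case 2: such a solution exists.* For each of the finitely many bases $\beta$ of $Z(q)$, solve $\beta+Gw=c+Ct$. This expresses $Z(q)\cap\Phi$ as a finite union of linear sets $x+E\mathbb N^h$. The columns of $E$ are the vectors $Gw=Ct$ given by the generators of the homogeneous solutions.

Let $J$ be the set of zero rows of $E$. By the case assumption, every positive integer combination of the columns of $E$ is a $J$-direction. In particular, $J$ is active.

If $J$ is descending and $x|_J\in U_J(q)$, then $x+E\mathbb N^h$ fits $\mathrm{Reach}(q)\cap\Phi$ by goodness, and we output it. Otherwise, apply Lemma 6.4 to $a=x|_J$, and output approximations of the resulting sets $Y_T(q)\cap\Phi$. These cover the compliant values in $x+E\mathbb N^h$, and they fit $\mathrm{Reach}(q)\cap\Phi$. ∎

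### 6.4 Proof of Proposition 6.1

Start with the small steps as the known steps, and repeat the following round.

For each rule and position, consider the non-compliant steps whose side value, if any, lies in $\mathrm{Comp}$. They form a subset of the real non-compliant steps. By Lemmas 6.5 and 2.3, this pair of sets is approximable. Compute an approximation whose bases are as in Lemma 2.3(a).

If all these approximations are empty, then every run is compliant. Indeed, a smallest non-compliant run would have compliant subruns and a non-compliant step at its root. Thus $\mathrm{Comp}=\mathrm{Reach}$, and Lemma 6.5 proves the proposition. In this situation **every real step is compliant**.

Otherwise, a base gives a real non-compliant step.

- If it violates (C2), make it known, and initialize $U_J$ for every newly descending $J$. Sets that were descending remain so.
- If it violates (C3) for some $J$ and $a$, add the upward closure of $a+\Delta(\pi)|_J$ to the corresponding set $U_J$. Lemma 6.2(ii) justifies this.

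Each round strictly enlarges one of finitely many upward-closed sets of vectors of natural numbers. By Dickson's lemma, the process terminates. ∎

Together with Proposition 4.1, this completes the induction step for (A).

## 7 From Approximations to Semilinear Inductive Invariants

We now prove (I) for weight at most $k$. The first lemma replaces the sets $W$ in a restriction by semilinear sets.

**Lemma 7.1.** Suppose the system of Lemma 3.4 satisfies (I), and let $\Phi\supseteq X$ be a semilinear family. There are semilinear families $\widetilde X\subseteq\Phi$ and $\widetilde W\supseteq W$ with the following property: if a rule with head in $Q'$ is applied to children in $\widetilde X\cup\widetilde W$, and the result is below $B$ on $T$, then the result is in $\widetilde X$.

*Proof.* Take for $\widetilde X$ an invariant of that system contained in $\Phi$. Fix a rule $r$ and a set of inner children. Consider the tuples $(t,(s_j)_j)$ for which some inner children in $\widetilde X$ give a result that is below $B$ on $T$ but outside $\widetilde X$. They form a semilinear set, which is disjoint from $R_r\times\prod_jW(q_j)$. Apply Lemma 2.3(b), and intersect the resulting supersets of $W$ over all rules and choices. ∎

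Apply this lemma to the thin sets, in order of decreasing $|T|$. Inside any prescribed semilinear supersets of the $Y_T$, we obtain semilinear families $\widetilde Y_T$ with the following property:

> **(∗)** If a rule is applied to children in $\bigcup_{\emptyset\ne T'\subseteq T}\widetilde Y_{T'}$, and the result is below $B$ on $T$, then the result is in $\widetilde Y_T$.

### 7.1 Regular Systems

Use the data at the end of the saturation. Call a semilinear family *weakly closed* if it is closed under those rule applications all of whose steps are compliant. Finite intersections of weakly closed families are weakly closed. The family $Z\cap\mathbb N^d$ is weakly closed.

**Lemma 7.2.** For every linear set $\Phi$ disjoint from $\mathrm{Reach}(q)$, some weakly closed family $I$ satisfies $I(q)\cap\Phi=\emptyset$.

*Proof.* We follow the two cases of Lemma 6.5.

In Case 1, the induction hypothesis gives an invariant $I_\mu$ of $\Sigma_\mu$ that avoids $\Phi$ at all states $(q,m)$. Let $I(p)$ consist of the $s\in Z(p)\cap\mathbb N^d$ such that
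$$\mu\cdot s+\lambda(p)>\mu\cdot c\qquad\text{or}\qquad s\in I_\mu(p,\mu\cdot s).$$
Consider a compliant application to children in $I$. Its result lies in $Z$. If the result satisfies (1), so do the children. They then lie in $I_\mu$, and hence so does the result. So $I$ is weakly closed. It avoids $\Phi$ at $q$, since $\mu\cdot s\le\mu\cdot c$ on $\Phi$.

In Case 2, no linear set fits the empty set. So Lemma 6.4 applies to each of the sets $x+E\mathbb N^h$ that make up $Z(q)\cap\Phi$. For one such set, choose families $\widetilde Y_T$ satisfying (∗) and avoiding $\Phi$ at $q$. Put
$$I(p)=\{s\in\mathbb N^d:s\in\widetilde Y_T(p)\text{ for every }T\text{ with }s\in L_T(p)\}.$$
By property 2 of Lemma 6.4 and (∗), this family is weakly closed. By property 1, it avoids $x+E\mathbb N^h$ at $q$. Intersect these families with each other and with $Z$. ∎

Every real step is compliant. By Lemma 2.3(b), there is therefore a semilinear family $S\supseteq\mathrm{Reach}$ such that every step with side value in $S$ is compliant.

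Given semilinear sets $\Phi(q)\supseteq\mathrm{Reach}(q)$, apply Lemma 7.2 to each linear component of the complement of each $\Phi(q)\cap S(q)$. The intersection of the resulting families is weakly closed and contained in $S$, so it is an invariant. It is also contained in $\Phi$. This proves (I) for regular systems.

### 7.2 Arbitrary Systems

We go backwards through the stages of Proposition 4.1.

*Stage 3.* Without binary rules, take the union of the invariants of the systems with one nullary rule. For those with no large state, use the construction given for Stage 1 below.

With binary rules, first take an invariant $I'\subseteq\Phi$ of $\Sigma'$. Then take an invariant $I''\subseteq\Phi$ of the system without binary rules, subject to one more condition: for each binary rule $r$ and position $j$, every $s\in I''(q_j)$ with $s\ge x_j(b_r)$ lies in $I'(q_j)$. This condition is semilinear and $N$ satisfies it, so $I''$ exists by induction. A binary rule applied in $I'\cup I''$ has both children in $I'$. Hence $I'\cup I''$ is an invariant of $\Sigma$.

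*Stage 2.* Apply Lemma 7.1 to the components in reverse topological order. Require the sets chosen for each component to lie inside the supersets $\widetilde W$ obtained so far.

*Stage 1.* Lemma 7.1 gives sets $\widetilde X$ on the large states and supersets $\widetilde W$ on the others. With the bound $B$ of Section 4, choose families $\widetilde Y_{\{i\}}$ satisfying (∗) and contained in $\Phi\cap\widetilde W$ on the non-large states. Put $I=\widetilde X$ on the large states. On the others, put
$$I(q)=\bigcup_{T\ne\emptyset}\Big(D_T(q)\cap\bigcap_{i\in T}\widetilde Y_{\{i\}}(q)\Big).$$

Lemma 7.1 gives closure under rules with a large head. Consider a rule with a non-large head $q$, applied to children in $I$. No child has a large state, since otherwise Lemma 4.3 would put the result in $D_\emptyset(q)=\emptyset$. By Lemma 4.3, the result lies in $D_T(q)$ for a nonempty $T$ contained in the sets $T_i$ of all the children. By (∗), it lies in $\widetilde Y_{\{i\}}(q)$ for every $i\in T$. So $I$ is an invariant.

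This completes the induction and proves (A) and (I).

## 8 Complexity

For increasing functions $f$ with $f(n)>n$, define
$$\Theta_0(f)(n)=f^{n+1}(n),\qquad\Theta_{l+1}(f)(n)=\Theta_l^{\,n+1}(f)(n),$$
where exponents denote iteration. Applied to the successor function, $\Theta_l$ gives the fast-growing function $F_{\omega^l}$. Also $F_{\omega^\omega}(n)=F_{\omega^{n+1}}(n)$. See [17] for these functions and the classes $\mathbf F_\alpha$.

The operators are monotone in $f$ and $l$. For $n\geq1$, they satisfy $\Theta_l\circ\Theta_{l'}\le\Theta_{\max(l,l')+1}$. From now on, $f$ dominates the tower function, and numbers are written in unary.

We use the following weak form of the length function theorem for Dickson's lemma [9]. Consider a sequence in a disjoint union of $n$ copies of $\mathbb N^n$ that has no increasing pair and whose $i$th term has entries at most $f^i(n)$. Its length is at most $\Theta_2(f)(n)$.

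**Proposition 8.1.** There is a constant $c$ with the following property. Let $\Sigma$ have weight at most $k$, and at most $n_0$ states, rules and counters. Suppose that, for all $n\ge n_0$, the algorithms of its rule relations take time at most $f(n)$ on inputs of size at most $n$. Then the algorithms for $\mathrm{Reach}(q)$ take time at most $\Theta_{c(k+1)}(f)(n)$ for all $n\ge n_0$.

*Proof.* We use induction on $k$. The case $d=0$ is immediate. Our algorithms combine subroutines in four ways.

1. They make a bounded number of successive rounds of calls, with elementary computations in between. This includes computing the thresholds of Lemma 5.3 from those of the rules. If $g$ bounds the subroutines, the cost is a fixed iterate of $g$.
2. They perform recursions whose depth is bounded by the size of the data, with inputs computed by the subroutines. This covers Lemma 2.3, and following a chain of applications of Lemma 6.2(ii). The cost is at most a fixed iterate of $\Theta_0$ applied to $g$.
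3. They perform searches governed by sequences with no increasing pair. This happens for Karp–Miller trees, for plans and for the saturation. Each term is bounded by a fixed iterate of $g$ applied to the size of the preceding data. The cost is at most a fixed iterate of $\Theta_2$ applied to $g$.
4. They nest, at most $n$ times, a construction that turns a time bound $g$ into $\Theta_l(g)$. This turns $g$ into at most $\Theta_{l+1}(g)$.

Each operation raises the index of $\Theta$ by at most an absolute constant.

By induction, solving a system of smaller weight turns $g$ into $\Theta_{ck}(g)$. Here the new $n_0$ is the size of that system, which has been computed by an earlier subroutine. Thin sets nest at most $d$ such constructions, so they have index $ck+O(1)$.

The algorithm for regular systems, including normalization and Stage 3, is a bounded combination of operations 1–3 over these subroutines. So it also has index $ck+O(1)$. Stage 2 nests it at most $|Q|$ times, and Stage 1 adds boundedly many operations. The total index is $ck+O(1)$, with a constant independent of $c$ and $k$. Choose $c$ at least this constant. ∎

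Semilinear relations have elementary approximation algorithms, and the weight is at most $2d+1$. The total running time is therefore at most $F_{\omega^{O(d)}}$ of an elementary function of the input size. This proves (C) and completes the proof of Theorem 3.1.

## 9 Conclusion

Semilinear inductive invariants characterize unreachability in a model containing BVAS, EBVASS and pushdown VASS. Reachability in this model is decidable in hyper-Ackermannian time.

We have not determined the exact complexity. The best lower bound known to us, even for the whole model, is the Ackermann bound for vector addition systems [6, 15]. For plain BVAS, the natural sharp statement is Ackermann-completeness, and it remains open. Our analysis exceeds Ackermannian bounds because storing a counter or a linear form in the states can create a long chain of strongly connected components, each of which queries those below it. An Ackermannian bound along these lines would need to control such chains when there is no pairing.

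## References

1. C. Bizière, J. Leroux, G. Sutre. Solving the reachability problem for branching vector addition systems via semilinear inductive invariants. arXiv:2607.09558, 2026.
2. C. Bizière, J. Leroux, G. Sutre. Bridging the gap between plain VASS and branching VASS. arXiv:2609.15869, 2026.
3. C. Bizière, J. Leroux, G. Sutre. A forward-only construction of semilinear inductive invariants for VAS. arXiv:2606.27166, 2026.
4. M. Bojańczyk, C. David, A. Muscholl, T. Schwentick, L. Segoufin. Two-variable logic on data trees and XML reasoning. PODS 2006.
5. C. Cotton-Barratt, A. Murawski, C.-H. L. Ong. ML and extended branching VASS. ESOP 2017.
6. W. Czerwiński, Ł. Orlikowski. Reachability in vector addition systems is Ackermann-complete. FOCS 2021.
7. P. de Groote, B. Guillaume, S. Salvati. Vector addition tree automata. LICS 2004.
8. S. Demri, M. Jurdziński, O. Lachish, R. Lazić. The covering and boundedness problems for branching vector addition systems. J. Comput. Syst. Sci., 2013.
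9. D. Figueira, S. Figueira, S. Schmitz, Ph. Schnoebelen. Ackermannian and primitive-recursive bounds with Dickson's lemma. LICS 2011. See also S. Schmitz, Ph. Schnoebelen, *Algorithmic Aspects of WQO Theory*, lecture notes, 2012, Chapter 2.
10. R. Guttenberg, W. Czerwiński, S. Lasota. Reachability and related problems in vector addition systems with nested zero tests. arXiv:2502.07660, 2025.
11. R. Guttenberg, E. Keskin, R. Meyer. PVASS reachability is decidable. arXiv:2504.05015, 2025.
12. F. Jacquemard, L. Segoufin, J. Dimino. FO²(<,+1,∼) on data trees, data tree automata and branching vector addition systems. Log. Methods Comput. Sci. 12(2:3), 2016.
13. R. Lazić, S. Schmitz. Nonelementary complexities for branching VASS, MELL, and extensions. ACM Trans. Comput. Log., 2015.
14. J. Leroux. Vector addition system reachability problem: a short self-contained proof. POPL 2011.
15. J. Leroux. The reachability problem for Petri nets is not primitive recursive. FOCS 2021.
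16. J. Leroux, S. Schmitz. Reachability in vector addition systems is primitive-recursive in fixed dimension. LICS 2019.
17. S. Schmitz. Complexity hierarchies beyond Elementary. ACM Trans. Comput. Theory, 2016.
18. A. Schrijver. *Theory of Linear and Integer Programming*. Wiley, 1986.
19. K. N. Verma, J. Goubault-Larrecq. Karp–Miller trees for a branching extension of VASS. Discrete Math. Theor. Comput. Sci., 2005.

## Appendix A. Proof of Lemma 2.3

Unions and intersections with semilinear sets are immediate. For a projection, query the preimage of $\Phi$ and project the answer.

We use one observation throughout: a linear set that fits a subset of an affine space is contained in that space. This follows by comparing two consecutive large values of $n$.

*Products.* It suffices to treat $S_1\times S_2$ and a linear query $\Phi=c+C\mathbb N^l$. Approximate $S_1$ and $S_2$. Consider each product $L_1\times L_2=b+A\mathbb N^k$ of returned sets, with $L_i=b_i+A_i\mathbb N^{k_i}$. It fits $S_1\times S_2$.

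Suppose $Au=Ct$ has a solution with $u$ positive and $t\geq 0$. Solve $b+Au=c+Ct$ and output the resulting linear sets, which cover $(L_1\times L_2)\cap\Phi$. Every positive combination of their periods is $Au$ for a positive $u$. So they fit $(S_1\times S_2)\cap\Phi$, with thresholds obtained from those of the factors.

Otherwise, Fact 2.1 gives $\mu=(\mu_1,\mu_2)$, and $\mu_iA_i\ne0$ for some $i$. On $(L_1\times L_2)\cap\Phi$ we have
$$0\le\mu_i\cdot(x_i-b_i)\le\mu\cdot(c-b).$$
For each of these finitely many values, query $S_i$ with the corresponding hyperplane section of $L_i$. Continue recursively with each returned set in place of $L_i$. Its dimension is smaller, so the recursion depth is at most the ambient dimension.

*Part (a).* Let $L=b+A\mathbb N^k$ be returned on query $\Phi$. Use a threshold to find $u\geq0$ with $b'=b+Au\in S\cap\Phi$. Output $L'=b'+A\mathbb N^k$, which still fits $S\cap\Phi$.

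Every linear component $M$ of $L\setminus L'$ has smaller dimension than $L$. Otherwise, the sum of the periods of $M$ would lie in the relative interior of the cone of $A$. A multiple of it would then be $Aw$ with $w$ positive, and $M$ would meet $L'$. Recursively query $\Phi\cap M$ for each component $M$. The depth is again bounded by the dimension.

*Part (b).* For two factors, the product algorithm outputs nothing on the query $\Psi$. It has made finitely many queries to $S_i$. Let $\widetilde S_i$ be the set of points that, for each of these queries, are either outside the query or covered by its answer. This is a semilinear superset of $S_i$. The covering argument above applies to $\widetilde S_1\times\widetilde S_2$, so this product is disjoint from $\Psi$. For more factors, iterate.

*Pairs.* In the constructions above, the covering arguments use only the covering property of the answers, and the fitting arguments use only the fitting property. So they apply unchanged to pairs. ∎

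## Appendix B. Proof of Lemma 4.2

A *label* is a pair $(q,v)$ with $v\in(\mathbb N\cup\{\omega\})^d$. Write $v[M]$ for $v$ with each $\omega$ replaced by $M$.

Given a rule and child labels $(q_i,v_i)$, the set of results on children $s_i\le v_i$ is approximable. Its downward closure is therefore described by finitely many computable vectors: for each returned set $b+A\mathbb N^k$, take $b$ and put $\omega$ on the supports of the periods. Keep the maximal vectors and call them *successors*. By monotonicity, a successor has $\omega$ wherever some $v_i$ does.

We build labelled trees bottom-up. Choose a rule with head $q$, *open* trees for its children, and a successor $v$ of their root labels. While some descendant has a label $(q,v_0)$ with $v_0\le v$ and $v_0(i)<v(i)<\omega$ for some $i$, replace all such entries of $v$ by $\omega$. The new tree has root label $(q,v)$. It is open unless some proper descendant has a label $(q,v_0)$ with $v\le v_0$.

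*Termination.* Going up a branch of an open tree, two labels with the same state and the same $\omega$-entries never form an increasing pair. Such labels would be equal after the replacements, and openness excludes this. Along a longest branch, the node at height $i$ has finite entries bounded by the $i$th iterate of a fixed function, given by the cost of computing successors. The lemmas of Dickson and König therefore bound the height. So there are finitely many trees.

*Completeness.* By induction on runs, every reachable value lies below the root label of an open tree with the same state. If the tree built for a run is not open, use the descendant that dominates its label.

*Soundness.* We prove two statements for each root label $(q,v)$, by induction on the construction.

1. For every $M$, we have $v[M]\in{\downarrow}\mathrm{Reach}(q)$.
2. For every $M$ and every proper descendant $(p,v_0)$, some real path from $p$ to $q$ takes a value $s_0\le v_0$ to a value at least $v[M]$.

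For a successor, some instance takes values $s_i\le v_i$ to a result at least $v[M]$. Statement 1 for the children provides reachable values above the $s_i$. This gives statement 1 for the root, and a suitable real step from each child. Composing with statement 2 for that child gives statement 2 for the root.

For a replacement caused by $(q,v_0)$, apply statement 2 with $M$ larger than all finite entries of $v_0$. This gives a real loop whose effect is nonnegative on the finite coordinates of $v_0$, and positive on the replaced ones. The remaining coordinates are $\omega$ in $v$. For any $n$, the loop can therefore be iterated $n$ times from $v[M']$, if $M'$ is large enough. Appending these iterations preserves both statements for the new label.

The root labels of the open trees thus describe ${\downarrow}\mathrm{Reach}$. ∎
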